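\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\vb}[1]{\mathbf{#1}}
\newcommand{\fdeg}{\operatorname{Fdeg}}

\title[Artin's Conjecture for diagonal forms]{Artin's Conjecture for systems of diagonal forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the \emph{functional degree} of maps between abelian groups, we prove
that $r$ diagonal forms of degree $k$ in more than $rk^2$ variables have a
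common nontrivial zero over every finite extension of $\Q_p$ with $p$ odd.
Over $\Q_2$, we obtain the same for all $k \notin \{2,4,8\}$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

E.~Artin conjectured that $r$ forms of degree $k$ in $s > rk^2$ variables over
a finite extension $K$ of $\Q_p$ always have a common nontrivial zero. The
analogous statement for power series fields over finite fields follows from
Chevalley's Theorem \cite{La}, and the conjecture holds if $p$ is large in terms
of $r$ and $k$ \cite{AK}. It fails in general \cite{Te}, and its version for
forms of different degrees fails even for diagonal forms \cite{Wo}. What has
remained open is the case of a system
\begin{equation} \label{eq:sys}
  a_{i1} x_1^k + \cdots + a_{is} x_s^k = 0 \qquad (i = 1, \ldots, r)
\end{equation}
of diagonal forms of the same degree.

For $K = \Q_p$, H.~Davenport and D.J.~Lewis proved this case for $r = 1$
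\cite{DL1}, and for $r = 2$ and odd $k$ \cite{DL2}. J.~Br\"udern and H.~Godinho
treated pairs of forms for most even degrees \cite{BG2}, and M.S.~Kaesberg
completed the case $r = 2$, $p \ge 5$ \cite{Ka}. For arbitrary $r$, the number
of variables known to suffice was of order $r^2 k^3 \log (rk)$ in \cite{DL3},
$r k^3 \log (rk)$ in \cite{LPW}, $r^3 k^2$ in \cite{BG1}, and $r^2 k^2$ in
\cite{Kn}. For arbitrary $K$, the best bound known to us is due to C.~Skinner
\cite{Sk}: it suffices that $s > 3 r^2 k^2$ if $p$ is odd, and that
$s > 8 r^2 k^2$ if $p = 2$. Over extension fields, the conjecture has been open
even for one form; D.B.~Leep and L.~Sordo Vieira proved it for $r = 1$ when
$p$ is odd and $K$ is unramified \cite{LSV}.

We prove the conjecture for all $r$, all $k$, and all $K$ of odd residue
characteristic: \emph{if $p$ is odd and $s > rk^2$, then~\eqref{eq:sys} has a
nontrivial solution in $K$} (Theorem~\ref{thm:artin}). For $K = \Q_p$ and
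$k = p-1$, this bound is best possible. For $p = 2$, we obtain the conjecture
over every $K$ unless $k = 2^\nu$ or $k = 3 \cdot 2^\nu$ with $\nu \ge 1$, and
over $\Q_2$ unless $k \in \{2,4,8\}$ (Theorem~\ref{thm:Qp}). We do not settle
these remaining dyadic cases, but we show that $s > 2rk^2$ suffices in all of
them. The main step is a version of Chevalley's Theorem for diagonal
congruences modulo the $N$-th power of the maximal ideal, in which the number
of variables grows linearly in $N$ (Theorem~\ref{thm:chev}). It also applies
when each variable has its own exponent (Theorem~\ref{thm:general}). For odd
$k \ge 3$ and $K = \Q_p$, we add that $s > 4rk\log_2 k$ suffices
(Theorem~\ref{thm:odd}).

Our tool is the \emph{functional degree} of E.~Aichinger and J.~Moosbauer
\cite{AM}, which measures a function between abelian groups by the power of the
augmentation ideal that annihilates it. It does not depend on a representation
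by polynomials, and so the ramification of $K$ plays no role in our degree
computations. We count digits against equations as one does for power series
\cite{La}, and we estimate character sums $p$-adically as in \cite{Ax}; the
saving that comes from the additivity of the Frobenius map goes back to
\cite{MM}. The obstacle to such a count in characteristic $0$ is that carries
make the degree grow exponentially from one digit to the next (cf.\ \cite{Sc}).
The new ingredient, Lemma~\ref{lem:descent}, avoids it. If a combination of
characters of $x^k$ vanishes on the units, then it splits into parts that
vanish separately, and up to a common factor, each part involves only
characters of small order.

\section{The functional degree} \label{sec:fdeg}

We put $\N := \{1,2,\ldots\}$, $\N_0 := \N \cup \{0\}$, and
$\ul{n} := \{1, \ldots, n\}$. Let $A$ and $B$ be abelian groups. For $a \in A$
and $g : A \to B$, let $(\tau_a g)(x) := g(x+a)$ and $\Delta_a := \tau_a - 1$.
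The $\Delta_a$ generate the augmentation ideal of the group ring $\Z[A]$, and
we call $\Delta_{a_1} \cdots \Delta_{a_n} g$ an \emph{$n$-fold difference}
of~$g$. The \emph{functional degree} $\fdeg (g)$ is the least $n \in \N_0$ such
that all $(n+1)$-fold differences of $g$ vanish, and it is $\infty$ if there is
no such $n$. We use the following results from \cite{AM}.

\begin{lem}[{\cite[Lemma~3.1, Theorem~4.2, Lemmas~6.1 and~12.1]{AM}}] \label{lem:AM}
  \mbox{}
  \begin{enumerate}
  \item \label{it:hom} Group homomorphisms have functional degree at most $1$.
  \item \label{it:comp} If $g$ and $h$ are composable and of finite degree, then
    $\fdeg (h \circ g) \le \fdeg (h) \cdot \fdeg (g)$.
  \item \label{it:prod} If $g$ and $h$ map $A$ into a ring, then
    $\fdeg (gh) \le \fdeg (g) + \fdeg (h)$.
  \item \label{it:digit} On a field of characteristic $p$, the degree of
    $x \mapsto x^k$ is at most the digit sum $s_p (k)$ of $k$ in base $p$.
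  \end{enumerate}
\end{lem}

For a homomorphism $\varphi : A' \to A$ and $a \in A'$, we have
\begin{equation} \label{eq:pull}
  \Delta_a (g \circ \varphi) = (\Delta_{\varphi(a)} g) \circ \varphi.
\end{equation}
In particular, $\fdeg (g \circ \varphi) = \fdeg (g)$ if $\varphi$ is surjective.

Throughout, $K$ is a finite extension of $\Q_p$ with ring of integers $\OO$,
uniformizer $\pi$, and residue field $F$ of order $q = p^f$. We write $\Z_p$
for the $p$-adic integers, $V := \OO / p\OO$, and $\ol{x}$ for the class of
$x \in \OO$ in $V$. The Teichm\"uller map $\omega : F \to \OO$ is
multiplicative. Its values lie in the ring of integers of the maximal
unramified subfield of $K$, whose maximal ideal is generated by $p$. Hence
$a \mapsto \ol{\omega(a)}$ is additive, and
\begin{equation} \label{eq:sigma}
  \sigma : F \times V \to V, \qquad (a, \ol{y}) \mapsto \ol{\omega(a) + \pi y}
\end{equation}
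is a group homomorphism. We always write an exponent $k \in \N$ as
$k = p^\nu k_0$ with $p \nmid k_0$.

Let $\Lambda$ be the valuation ring of an algebraic closure of $\Q_p$, let $v$
be its valuation with $v(p) = 1$, and let $\mu \subseteq \Lambda$ be the group
of roots of unity of $p$-power order. If $\zeta \in \mu$ has order $p^{i+1}$
with $i \in \N_0$, then
\begin{equation} \label{eq:zeta}
  v (\zeta - 1) = \frac{1}{p^i (p-1)}.
\end{equation}
Unless stated otherwise, a \emph{character} of an abelian group is a
homomorphism into $\mu$, and a character of a ring is a character of its
additive group.

\section{The degree of power functions} \label{sec:powers}

Modulo a small power of $p$, the function $x \mapsto x^k$ may have degree much
smaller than $k$.

\begin{lem}[Powers] \label{lem:power}
  Let $R$ be a commutative ring, let $k = p^\nu k_0$, and let
  $0 \le j \le \nu$. Then $x \mapsto x^k$ induces a function
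  $R/pR \to R/p^{j+1}R$ of functional degree at most $p^j k_0$.
\end{lem}
\begin{proof}
  For $i \ge 1$, the binomial theorem shows that $x - y \in p^i R$ implies
  $x^p - y^p \in p^{i+1} R$. Hence $x \mapsto x^{p^j k_0}$ induces a function
  $h : R/pR \to R/p^{j+1}R$. The composition of $h$ with the projection
  $R \to R/pR$ is a product of $p^j k_0$ group homomorphisms. Thus
  $\fdeg (h) \le p^j k_0$ by Lemma~\ref{lem:AM} and~\eqref{eq:pull}. The
  function in question is $h \circ \varphi$, where
  $\varphi (x) := x^{p^{\nu - j}}$ is an endomorphism of $R/pR$. Now we apply
  Lemma~\ref{lem:AM}\eqref{it:comp}.
\end{proof}

We let $w(k)$ be the functional degree of $F \to F$, $a \mapsto a^k$. By
Lemma~\ref{lem:AM}\eqref{it:digit},
\begin{equation} \label{eq:w}
  w(k) \le s_p (k) = s_p (k_0).
\end{equation}

\begin{lem}[Powers of Teichm\"uller representatives] \label{lem:teich}
  For every $j \in \N_0$, the function $F \to \OO / p^{j+1} \OO$ induced by
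  $a \mapsto \omega(a)^k$ has functional degree at most $p^j w(k)$.
\end{lem}
\begin{proof}
  We obtain this function by applying first $a \mapsto a^k$, then the
  homomorphism $F \to V$, $b \mapsto \ol{\omega (b^{1/p^j})}$, and finally the
  function $V \to \OO/p^{j+1}\OO$ induced by $x \mapsto x^{p^j}$. The last one
  has degree at most $p^j$ by Lemma~\ref{lem:power}, and so the claim follows
  from Lemma~\ref{lem:AM}\eqref{it:comp}.
\end{proof}

\section{Functions with decaying differences} \label{sec:decay}

We will work with functions into $\Lambda$ whose degree grows at most linearly
with the precision. For each $d \in \N$, we fix $\rho_d \in \Lambda$ with
\[
  v (\rho_d) = \frac{1}{d (p-1)}.
\]

\begin{de}
  Let $A$ be an abelian group, and let $d \in \N$. Then $\RR_d (A)$ is the set
  of all $g : A \to \Lambda$ such that for every $n \in \N$, the reduction of
  $g$ modulo $\rho_d^n \Lambda$ has functional degree less than $n$.
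\end{de}

Equivalently, for every $n$, all $n$-fold differences of $g$ take their values
in $\rho_d^n \Lambda$. Hence $\RR_d (A) \subseteq \RR_{d'} (A)$ if $d \le d'$.

\begin{lem} \label{lem:Rprop}
  Let $A$ be an abelian group, let $d \in \N$, and let $g \in \RR_d (A)$.
  \begin{enumerate}
  \item \label{it:R1} $\RR_d (A)$ is a $\Lambda$-algebra that contains the
    constant functions.
  \item \label{it:R2} If $\varphi : A' \to A$ is a homomorphism, then
    $g \circ \varphi \in \RR_d (A')$.
  \item \label{it:R3} For $a \in A$, we have $\tau_a g \in \RR_d (A)$ and
    $\Delta_a g \in \rho_d \, \RR_d (A)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  In~\eqref{it:R1}, only products need an argument. By repeated use of
  $\Delta_a (gh) = (\Delta_a g)(\tau_a h) + g \, (\Delta_a h)$, an $n$-fold
  difference of $gh$ is a sum of terms, each of which is the product of an
  $i$-fold difference of $g$ and a shifted $(n-i)$-fold difference of $h$ for
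  some $i$. Item~\eqref{it:R2} follows from~\eqref{eq:pull}.
  For~\eqref{it:R3}, we note that shifts commute with differences, and that an
  $n$-fold difference of $\Delta_a g$ is an $(n+1)$-fold difference of $g$.
\end{proof}

The proof of Warning's First Theorem in \cite{AM} rests on the vanishing of the
sum of all values of a function of small degree \cite[Lemma~11.1]{AM}. We need
a $p$-adic form of this fact that allows a parameter; for related congruences,
see \cite{Wi}.

\begin{lem}[Summation] \label{lem:sum}
  Let $A$ be an abelian group, let $d \in \N$, and let
  $g \in \RR_d (F \times A)$. Then the function
  $y \mapsto \sum_{a \in F} g (a, y)$ lies in $\rho_d^{f(p-1)} \, \RR_d (A)$.
\end{lem}
\begin{proof}
  Let $e_1, \ldots, e_f$ be a basis of $F$ over its prime field, and let
  $T_i := \tau_{(e_i, 0)}$. Then
  \[
    \sum_{a \in F} \tau_{(a,0)} = \prod_{i=1}^f (1 + T_i + \cdots + T_i^{p-1}).
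  \]
  In $\Z[T]$, we have $1 + T + \cdots + T^{p-1} \equiv (T-1)^{p-1} \pmod p$.
  Furthermore, $p \in \rho_d^{p-1} \Lambda$ because $d \ge 1$. Thus, by
  Lemma~\ref{lem:Rprop}\eqref{it:R3}, each of the $f$ factors maps
  $\RR_d (F \times A)$ into $\rho_d^{p-1} \RR_d (F \times A)$. It remains to
  compose with the homomorphism $y \mapsto (0,y)$.
\end{proof}

In the next lemma, functional degrees refer to the multiplicative group $\mu$
as codomain, whereas the conclusion refers to the additive group of $\Lambda$.

\begin{lem}[Roots of unity] \label{lem:exp}
  Let $A$ be an abelian group, let $d \in \N$, and let $g : A \to \mu$. We
  assume that for every $i \in \N_0$, the function $x \mapsto g(x)^{p^i}$ from
  $A$ to $\mu$ has functional degree at most $d/p^i$. Then $g \in \RR_d (A)$.
\end{lem}
\begin{proof}
  Let $x, a_1, \ldots, a_n \in A$. For $T \subseteq \ul{n}$, let
  $a_T := \sum_{l \in T} a_l$, and for every nonempty $S \subseteq \ul{n}$, let
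  \[
    c_S := \prod_{T \subseteq S} g (x + a_T)^{(-1)^{|S| - |T|}}.
  \]
  We first show
  \begin{equation} \label{eq:cS}
    c_S - 1 \in \rho_d^{|S|} \Lambda.
  \end{equation}
  This is clear if $c_S = 1$. Otherwise, let $p^{i+1}$ be the order of $c_S$.
  Then $c_S^{p^i} \neq 1$ is a value of a multiplicative $|S|$-fold difference
  of $g^{p^i}$, and therefore $|S| \le d/p^i$. By~\eqref{eq:zeta},
  \[
    v (c_S - 1) = \frac{1}{p^i (p-1)} \ge \frac{|S|}{d (p-1)},
  \]
  which proves~\eqref{eq:cS}.

  M\"obius inversion yields
  \[
    g (x + a_T) = g(x) \prod_{\varnothing \neq S \subseteq T} \big(1 + (c_S - 1)\big).
  \]
  We expand these products and take the alternating sum over $T$. A set
  $\mathcal{S}$ of nonempty subsets of $\ul{n}$ contributes to those $T$ that
  contain $\bigcup \mathcal{S}$, and these contributions cancel unless
  $\bigcup \mathcal{S} = \ul{n}$. Hence
  \[
    (\Delta_{a_1} \cdots \Delta_{a_n} g)(x)
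    = g(x) \sum_{\mathcal{S} \, : \, \bigcup \mathcal{S} = \ul{n}} \;
      \prod_{S \in \mathcal{S}} (c_S - 1).
  \]
  By~\eqref{eq:cS}, every summand lies in $\rho_d^n \Lambda$.
\end{proof}

\section{Characters of $k$-th powers} \label{sec:char}

We associate an ideal $J(k)$ of $\OO$ and a number $d(k)$ with each exponent
$k = p^\nu k_0$.

\begin{de} \label{de:Jd}
  If $p$ is odd or $k$ is odd, then
  \[
    J(k) := p^{\nu + 1} \OO \quad \text{and} \quad d(k) := k.
  \]
  If $p = 2$ and $k$ is even, then
  \[
    J(k) := 2^{\nu + 1} \pi \OO \quad \text{and} \quad
    d(k) := \max \, (k, \, 2^{\nu + 1} w(k)).
  \]
\end{de}

The ideal $J(k)$ is small enough for Hensel lifting.

\begin{lem} \label{lem:hensel}
  Let $x$ be a unit of $\OO$, and let $z \in J(k)$. Then there is
  $\tilde{x} \in x + p \OO$ with $\tilde{x}^k = x^k + z$.
\end{lem}
\begin{proof}
  Let $\mathfrak{a} := k^{-1} J(k)$, which is $p \OO$ or $2 \pi \OO$. Since
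  $1 + z/x^k \in 1 + k \mathfrak{a}$, it suffices to show that
  $u \mapsto u^k$ maps $1 + \mathfrak{a}$ onto $1 + k \mathfrak{a}$. If
  $p \nmid k$, this holds because $1 + \mathfrak{a}$ is a pro-$p$ group. If
  $p \mid k$, then a generator of $\mathfrak{a}$ has valuation greater than
  $1/(p-1)$. Hence the logarithm maps $1 + \mathfrak{a}$ isomorphically onto
  $\mathfrak{a}$, and $1 + k \mathfrak{a}$ onto $k \mathfrak{a}$
  \cite[Proposition~II.5.5]{Ne}, which implies the claim.
\end{proof}

We will now see that $J(k)$ is also large enough for Lemma~\ref{lem:exp} to
apply to the characters of $\OO / J(k)$.

\begin{lem} \label{lem:ringchar}
  Let $R$ be a commutative ring, and let $\lambda$ be a character of $R$ that is
  trivial on $p^{\nu+1} R$. Then $x \mapsto \lambda (x^k)$ induces a function
  in $\RR_k (R/pR)$.
\end{lem}
\begin{proof}
  By Lemma~\ref{lem:power}, the induced function $g$ is well defined. Let
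  $0 \le i \le \nu$. Then $\lambda^{p^i}$ is a character of
  $R / p^{\nu - i + 1} R$, and so Lemma~\ref{lem:power} with $j := \nu - i$
  gives $\fdeg (g^{p^i}) \le p^{\nu - i} k_0 = k/p^i$. For $i > \nu$, the
  function $g^{p^i}$ is constant. Thus Lemma~\ref{lem:exp} applies with
  $d := k$.
\end{proof}

\begin{lem} \label{lem:shallow}
  Let $\lambda$ be a character of $\OO$ that is trivial on $J(k)$. Then
  \[
    (a, \ol{y}) \mapsto \lambda \big( (\omega(a) + \pi y)^k \big)
  \]
  is a well defined function in $\RR_{d(k)} (F \times V)$.
\end{lem}
\begin{proof}
  If $p$ or $k$ is odd, we apply Lemma~\ref{lem:ringchar} with $R := \OO$ and
  compose with the homomorphism $\sigma$ from~\eqref{eq:sigma}.

  Now let $p = 2$, and let $k$ be even. On the polynomial ring $R := \OO[X]$, we
  define a character by $\lambda^* (P) := \lambda (P(\pi) - P(0))$. Since
  $P(\pi) - P(0) \in \pi \OO$ for all $P \in R$, it is trivial on
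  $2^{\nu+1} R$. We have
  \[
    \lambda \big( (\omega(a) + \pi y)^k \big) =
    \lambda \big( \omega(a)^k \big) \cdot
    \lambda^* \big( (\omega(a) + X y)^k \big).
  \]
  The mapping $(a, \ol{y}) \mapsto \omega(a) + Xy + 2R$ is a homomorphism from
  $F \times V$ to $R/2R$. Hence the second factor lies in $\RR_k (F \times V)$
  by Lemma~\ref{lem:ringchar}.

  Let $g(a) := \lambda (\omega(a)^k)$ be the first factor. The character
  $\lambda$ is trivial on $2^{\nu+2} \OO$. Thus, for $0 \le i \le \nu + 1$,
  Lemma~\ref{lem:teich} with $j := \nu + 1 - i$ yields
  $\fdeg (g^{2^i}) \le 2^{\nu + 1} w(k) / 2^i$, and for larger $i$, the function
  $g^{2^i}$ is constant. By Lemma~\ref{lem:exp}, $g \in \RR_{d(k)} (F)$. Now
  Lemma~\ref{lem:Rprop} shows that the product of the two factors lies in
  $\RR_{d(k)} (F \times V)$.
\end{proof}

\section{Functions that vanish on the units} \label{sec:descent}

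In this section and the next, we fix $k_1, \ldots, k_s \in \N$.

\begin{de}
  We let $\EE$ be the set of all finite $\Lambda$-linear combinations of
  functions of the form
  \[
    \OO^s \to \Lambda, \qquad
    \vb{x} \mapsto \prod_{j=1}^s \chi_j (x_j^{k_j}) \, g_j (\ol{x_j}),
  \]
  where each $\chi_j$ is a character of $\OO$ and $g_j \in \RR_{d(k_j)} (V)$.
\end{de}

There is no restriction on the orders of the characters $\chi_j$.

\begin{lem}[Descent] \label{lem:descent}
  Let $\Psi \in \EE$ and $j \in \ul{s}$. We assume that $\Psi (\vb{x}) = 0$
  whenever $x_j$ is a unit. Then there are $\Psi' \in \EE$ and
  $\gamma \in \Lambda$ with $v(\gamma) = f / d(k_j)$ such that for all
  $\vb{x} \in \OO^s$,
  \[
    \Psi (x_1, \ldots, x_{j-1}, \pi x_j, x_{j+1}, \ldots, x_s)
    = \gamma \, \Psi' (\vb{x}).
  \]
\end{lem}
\begin{proof}
  We may assume $j = 1$. Let $k := k_1$, $d := d(k)$, $J := J(k)$, and
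  $\gamma := \rho_d^{f(p-1)}$. We write the arguments of $\Psi$ as
  $(x, \vb{u}) \in \OO \times \OO^{s-1}$. Then
  \[
    \Psi (x, \vb{u}) = \sum_{l \in I} \chi_l (x^k) \, g_l (\ol{x}) \, H_l (\vb{u}),
  \]
  where $I$ is finite, $\chi_l$ is a character, $g_l \in \RR_d (V)$, and $H_l$
  collects the scalar and the factors that belong to the other variables. We
  partition $I$ into classes according to the restriction $\chi_l|_J$, and from
  each class $C$, we choose one of its characters and call it $\chi_C$. For
  $l \in C$, the character $\lambda_l := \chi_l / \chi_C$ is trivial on $J$.
  We then have
  \begin{equation} \label{eq:split}
    \Psi (x, \vb{u}) = \sum_C \chi_C (x^k) \, \Psi_C (x, \vb{u}),
  \end{equation}
  where
  \[
    \Psi_C (x, \vb{u}) := \sum_{l \in C} \lambda_l (x^k) \, g_l (\ol{x}) \, H_l (\vb{u}).
  \]

  We first prove that for every class $C$,
  \begin{equation} \label{eq:vanish}
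    \Psi_C (x, \vb{u}) = 0 \text{ whenever $x$ is a unit.}
  \end{equation}
  Let $x$ be a unit, let $z \in J$, and let $\tilde{x}$ be as in
  Lemma~\ref{lem:hensel}. Since $\tilde{x} \in x + p\OO$ and
  $\tilde{x}^k \in x^k + J$, we have
  $\Psi_C (\tilde{x}, \vb{u}) = \Psi_C (x, \vb{u})$ for all $C$. The element
  $\tilde{x}$ is a unit, and so
  \[
    0 = \Psi (\tilde{x}, \vb{u})
      = \sum_C \chi_C (z) \cdot \chi_C (x^k) \, \Psi_C (x, \vb{u}).
  \]
  This holds for all $z \in J$. The restrictions $\chi_C|_J$ are distinct
  characters of $J$, and hence linearly independent. Therefore all coefficients
  $\chi_C (x^k) \Psi_C (x, \vb{u})$ are $0$, which proves~\eqref{eq:vanish}.

  Now let $y \in \OO$. For $a \in F \setminus \{0\}$, the element
  $\omega(a) + \pi y$ is a unit. Thus~\eqref{eq:vanish} gives
  \[
    \Psi_C (\pi y, \vb{u})
    = \sum_{a \in F} \Psi_C (\omega(a) + \pi y, \vb{u})
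    = \sum_{l \in C} H_l (\vb{u}) \sum_{a \in F} G_l (a, \ol{y}),
  \]
  where
  \[
    G_l (a, \ol{y}) := \lambda_l \big( (\omega(a) + \pi y)^k \big) \cdot
                       g_l (\sigma (a, \ol{y})).
  \]
  By Lemmas~\ref{lem:shallow} and~\ref{lem:Rprop}, $G_l \in \RR_d (F \times V)$.
  Hence Lemma~\ref{lem:sum} provides $g_l' \in \RR_d (V)$ with
  $\sum_{a \in F} G_l (a, \ol{y}) = \gamma \, g_l' (\ol{y})$. Inserting this
  into~\eqref{eq:split}, we obtain
  \[
    \Psi (\pi y, \vb{u}) = \gamma \sum_C \sum_{l \in C}
       \chi_C (\pi^k y^k) \, g_l' (\ol{y}) \, H_l (\vb{u}).
  \]
  Since $z \mapsto \chi_C (\pi^k z)$ is a character of $\OO$, the double sum
  lies in $\EE$.
\end{proof}

\section{Chevalley's Theorem modulo $\pi^N$} \label{sec:chev}

Each application of Lemma~\ref{lem:descent} accounts for one digit of one
variable. This leads to the following result on congruences.

\begin{thm} \label{thm:chev}
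  Let $r, N \in \N$, let $M_1, \ldots, M_s \in \N_0$, and let $a_{ij} \in \OO$
  for $i \in \ul{r}$, $j \in \ul{s}$. We assume that
  \[
    \sum_{j=1}^s \frac{M_j}{d(k_j)} > r N.
  \]
  Then the system
  \begin{equation} \label{eq:cong}
    \sum_{j=1}^s a_{ij} x_j^{k_j} \equiv 0 \pmod{\pi^N} \qquad (i \in \ul{r})
  \end{equation}
  has a solution $\vb{x} \in \OO^s$ with $x_j \notin \pi^{M_j} \OO$ for at least
  one $j$.
\end{thm}
\begin{proof}
  Suppose that there is no such solution. We define
  \[
    \Psi (\vb{x}) := \sum_{\psi_1, \ldots, \psi_r} \; \prod_{i=1}^r
       \psi_i \Big( \sum_{j=1}^s a_{ij} x_j^{k_j} \Big),
  \]
  where each $\psi_i$ runs through the $q^N$ characters of $\OO$ that are
  trivial on $\pi^N \OO$. Every summand equals $\prod_j \chi_j (x_j^{k_j})$ with
  $\chi_j (z) := \prod_i \psi_i (a_{ij} z)$, and therefore $\Psi \in \EE$. By
  orthogonality, $\Psi (\vb{x}) = q^{rN}$ if $\vb{x}$ solves~\eqref{eq:cong},
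  and $\Psi (\vb{x}) = 0$ otherwise.

  We claim that for all integers $m_j$ with $0 \le m_j \le M_j$, there are
  $\Psi' \in \EE$ and $\gamma \in \Lambda$ with
  \begin{equation} \label{eq:iter}
    \Psi (\pi^{m_1} x_1, \ldots, \pi^{m_s} x_s) = \gamma \, \Psi' (\vb{x})
    \quad \text{and} \quad
    v(\gamma) = f \sum_{j=1}^s \frac{m_j}{d(k_j)}.
  \end{equation}
  This holds if all $m_j$ are $0$. Assume that it holds for
  $(m_1, \ldots, m_s)$, and that $m_j < M_j$. If $x_j$ is a unit, then
  $\pi^{m_j} x_j \notin \pi^{M_j} \OO$, and hence $\Psi' (\vb{x}) = 0$ by our
  supposition. Thus Lemma~\ref{lem:descent}, applied to $\Psi'$, allows us to
  increase $m_j$ by $1$. This proves the claim.

  We evaluate~\eqref{eq:iter} at $\vb{x} = 0$ with $m_j = M_j$ for all $j$.
  Since $\Psi (0) = q^{rN}$ and $\Psi' (0) \in \Lambda$, we obtain
  $f r N \ge f \sum_j M_j / d(k_j)$, which contradicts the assumption.
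\end{proof}

For example, if $p$ is odd, then $r$ diagonal congruences of degree $k$ modulo
$\pi^N$ in more than $rkN$ variables have a solution in which some variable is
a unit.

\section{Artin's Conjecture} \label{sec:artin}

We pass from congruences to the equations
\begin{equation} \label{eq:gensys}
  \sum_{j=1}^s a_{ij} x_j^{k_j} = 0 \qquad (i \in \ul{r})
\end{equation}
by a compactness argument.

\begin{lem} \label{lem:depth}
  Let $a_{ij} \in \OO$, and let $L$ be the least common multiple of
  $k_1, \ldots, k_s$. We assume that~\eqref{eq:gensys} has only the trivial
  solution in $\OO^s$. Then there is $c \in \N$ such that for every $M \in \N$,
  all solutions $\vb{x} \in \OO^s$ of~\eqref{eq:cong} with $N := LM + c$ satisfy
  $x_j \in \pi^{LM/k_j} \OO$ for all $j \in \ul{s}$.
\end{lem}
\begin{proof}
  Let $\vb{A} := (a_{ij})$ and
  $Y := \{ (x_1^{k_1}, \ldots, x_s^{k_s}) \mid \vb{x} \in \OO^s \}$. The set
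  $Y_0 := Y \setminus \pi^L \OO^s$ is compact, and $\vb{A}\vb{y} \neq 0$ for all
  $\vb{y} \in Y_0$. Hence there is $c \in \N$ with
  $\vb{A}\vb{y} \notin \pi^c \OO^r$ for all $\vb{y} \in Y_0$. Every nonzero
  $\vb{y} \in Y$ has the form $\pi^{Lt} \vb{y}_0$ with $t \in \N_0$ and
  $\vb{y}_0 \in Y_0$. If $\vb{A}\vb{y} \in \pi^{LM + c} \OO^r$, then $t > M$, and
  so $\vb{y} \in \pi^{LM} \OO^s$.
\end{proof}

\begin{thm} \label{thm:general}
  Let $K$ be a finite extension of $\Q_p$, let $r, k_1, \ldots, k_s \in \N$, and
  let $a_{ij} \in K$. If
  \[
    \sum_{j=1}^s \frac{1}{k_j \, d(k_j)} > r,
  \]
  then~\eqref{eq:gensys} has a nontrivial solution in $K^s$. For odd $p$, this
  condition reads $\sum_{j=1}^s k_j^{-2} > r$.
\end{thm}
\begin{proof}
  After clearing denominators, we have $a_{ij} \in \OO$. Suppose that there is
  no nontrivial solution, and let $L$ and $c$ be as in Lemma~\ref{lem:depth}.
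  For every $M \in \N$, Theorem~\ref{thm:chev} with $N := LM + c$ and
  $M_j := LM/k_j$ yields
  \[
    LM \sum_{j=1}^s \frac{1}{k_j \, d(k_j)} \le r \, (LM + c).
  \]
  For large $M$, this contradicts the assumption.
\end{proof}

For equal exponents, we obtain our main result.

\begin{thm} \label{thm:artin}
  Let $K$ be a finite extension of $\Q_p$ with residue field of order $q$, let
  $k = p^\nu k_0$ with $p \nmid k_0$, and let $a_{ij} \in K$. If $s > rk^2$,
  then the system~\eqref{eq:sys} has a nontrivial solution in $K^s$ in each of
  the following cases:
  \begin{enumerate}
  \item \label{it:a1} $p$ is odd or $k$ is odd;
  \item \label{it:a2} $p = 2$ and $k_0 \ge 5$;
  \item \label{it:a3} $q = 2$ and $k_0 = 3$.
  \end{enumerate}
  If $s > 2rk^2$, then it has a nontrivial solution for every $K$ and every $k$.
\end{thm}
\begin{proof}
  By Theorem~\ref{thm:general}, it suffices to show that $d(k) = k$ in the three
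  cases listed, and that $d(k) \le 2k$ in general. In case~\eqref{it:a1}, we have
  $d(k) = k$ by Definition~\ref{de:Jd}. So let $p = 2$, and let $k$ be even.
  By~\eqref{eq:w}, $w(k) \le s_2 (k_0) \le k_0$, and thus $d(k) \le 2k$.
  Moreover, $d(k) = k$ as soon as $2 w(k) \le k_0$. This inequality holds in
  case~\eqref{it:a2} because $2 s_2 (n) \le n$ for all $n \ge 4$. It holds in
  case~\eqref{it:a3} because $a \mapsto a^k$ is then the identity on $F$, whence
  $w(k) = 1$.
\end{proof}

\section{Powers of two over $\Q_2$} \label{sec:two}

For $K = \Q_p$, Theorem~\ref{thm:artin} leaves only the case $p = 2$,
$k = 2^\nu$. We treat it by translating the problem into one on zero sums in a
finite group. Let $H$ be the group of $k$-th powers of units of $\Z_p$. We call
a family $(b_i)_{i \in I}$ in a finite abelian $p$-group \emph{$H$-free} if
$\sum_{i \in S} h_i b_i \neq 0$ for every nonempty $S \subseteq I$ and all
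$h_i \in H$.

\begin{lem} \label{lem:free}
  Let $K = \Q_p$, $a_{ij} \in \Z_p$, and $p^k \in J(k)$. We assume
  that~\eqref{eq:sys} has only the trivial solution. Then there is $c \in \N$
  such that for every $M \in \N$, the group $(\Z / p^{kM + c} \Z)^r$ contains an
  $H$-free family with $sM$ members.
\end{lem}
\begin{proof}
  We take $c$ from Lemma~\ref{lem:depth}, and we let
  $\vb{a}_1, \ldots, \vb{a}_s$ be the columns of $(a_{ij})$. Our family consists
  of the classes of $p^{kt} \vb{a}_j$ with $j \in \ul{s}$ and $0 \le t < M$.
  Suppose that it is not $H$-free. Then
  $\sum_j y_j \vb{a}_j \equiv 0 \pmod{p^{kM+c}}$, where
  $y_j = \sum_{t < M} h_{jt} p^{kt}$ with $h_{jt} \in H \cup \{0\}$, not all $0$.
  If $t$ is minimal with $h_{jt} \neq 0$, then
  $y_j \in p^{kt} (h_{jt} + J(k))$. By Lemma~\ref{lem:hensel}, $y_j$ is then the
  $k$-th power of an element of valuation $t < M$. If there is no such $t$, then
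  $y_j = 0^k$. We have found a solution of the congruences that contradicts
  Lemma~\ref{lem:depth}.
\end{proof}

Products of factors $1 - \eta_i \chi(b_i)$ with suitably chosen roots of unity
$\eta_i$ are a standard tool for bounding Davenport's constant \cite{Me}, and
the $p$-adic valuations of such products were used in \cite{LS}. We adapt this
method to coefficients from $H$.

\begin{lem} \label{lem:random}
  Let $p = 2$, let $k = 2^\nu \ge 16$, and let $G$ be an abelian group of order
  $2^n$ with $n \in \N$. If $(b_1, \ldots, b_m)$ is an $H$-free family in $G$,
  then $m < kn$.
\end{lem}
\begin{proof}
  Let $Q := 4k$. By Lemma~\ref{lem:hensel}, $1 + Q \Z_2 \subseteq H$. Let
  $\mu_Q$ be the subgroup of order $Q$ of $\mu$. Dividing each element of $\mu$
  by a fixed representative of its coset modulo $\mu_Q$, we obtain a function
  $\theta : \mu \to \mu_Q$ with $\theta (\eta \zeta) = \eta \, \theta (\zeta)$
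  for all $\eta \in \mu_Q$ and $\zeta \in \mu$. In the sequel, $\chi$ runs
  through the characters of $G$. We first show that for every nonempty
  $S \subseteq \ul{m}$,
  \begin{equation} \label{eq:orth}
    \sum_{\chi} \prod_{i \in S} \theta (\chi (b_i)) = 0.
  \end{equation}
  Since the family is $H$-free, $b := \sum_{i \in S} b_i$ does not lie in the
  subgroup generated by $\{ Q b_i \mid i \in S \}$. Hence there is a character
  $\chi_0$ with $\chi_0 (b) \neq 1$ and $\chi_0 (b_i) \in \mu_Q$ for all
  $i \in S$. Replacing $\chi$ with $\chi_0 \chi$ permutes the summands
  in~\eqref{eq:orth} and multiplies each of them by $\chi_0 (b)$. This
  proves~\eqref{eq:orth}. Consequently, for all
  $\eta_1, \ldots, \eta_m \in \mu_Q$,
  \begin{equation} \label{eq:total}
    \sum_{\chi} \prod_{i=1}^m \big( 1 - \eta_i \, \theta (\chi (b_i)) \big) = 2^n.
  \end{equation}

  Suppose that $m \ge kn$. We will find $\eta_1, \ldots, \eta_m$ for which every
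  summand in~\eqref{eq:total} has valuation greater than $n$, which is a
  contradiction. To this end, we choose the $\eta_i$ independently and uniformly
  at random, fix $\chi$, and set
  \[
    X_i := 2k \cdot v \big( 1 - \eta_i \, \theta (\chi (b_i)) \big).
  \]
  The $X_i$ are independent. By~\eqref{eq:zeta}, $X_i = 2^l$ with probability
  $2^{-l-1}$ for $0 \le l \le \nu + 1$, and $X_i = \infty$ otherwise. Let
  $z := 0.9$ and $z^\infty := 0$. The expectation of $z^{X_i - 2}$ is at most
  \[
    \begin{split}
    \sum_{l = 0}^{\infty} \frac{z^{2^l - 2}}{2^{l+1}}
    &\le \frac{1}{2z} + \frac{1}{4} + \frac{z^2}{8} + \frac{z^6}{16}
        + \frac{z^{14}}{32} + \frac{z^{30}}{32} \\
    &< 0.5556 + 0.25 + 0.1013 + 0.0333 + 0.0072 + 0.0014 < 0.95.
    \end{split}
  \]
  If the summand belonging to $\chi$ has valuation at most $n$, then
  $\sum_i X_i \le 2kn \le 2m$, and so $\prod_i z^{X_i - 2} \ge 1$. By Markov's
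  inequality, this event has probability at most
  $0.95^m \le 0.95^{16 n} < 2^{-n}$. There are $2^n$ characters, and hence with
  positive probability, none of these events occurs.
\end{proof}

\begin{thm} \label{thm:Qp}
  Let $p$ be a prime, and let $r, k \in \N$. If $p = 2$, we assume
  $k \notin \{2,4,8\}$. Then every system of $r$ diagonal forms of degree $k$
  over $\Q_p$ in $s > rk^2$ variables has a nontrivial zero in $\Q_p^s$.
\end{thm}
\begin{proof}
  By Theorem~\ref{thm:artin}, we may assume $p = 2$ and $k = 2^\nu \ge 16$. Then
  $2^k \in J(k) = 4k \Z_2$. We scale the coefficients into $\Z_2$. If there is no
  nontrivial zero, then Lemmas~\ref{lem:free} and~\ref{lem:random} give
  $sM < kr \, (kM + c)$ for all $M \in \N$, and therefore $s \le rk^2$.
\end{proof}

\section{Odd degrees over $\Q_p$} \label{sec:odd}

For odd $k$, we have $-1 \in H$. Lemma~\ref{lem:free} then allows us to extend
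the pigeonhole argument for one form \cite{CS} to systems, with a bound that is
linear in~$r$.

\begin{thm} \label{thm:odd}
  Let $p$ be a prime, and let $k \ge 3$ be odd. Then every system of $r$
  diagonal forms of degree $k$ over $\Q_p$ in $s > 4 r k \log_2 k$ variables has
  a nontrivial zero in $\Q_p^s$.
\end{thm}
\begin{proof}
  Since $k \ge \nu + 1$, we have $p^k \in J(k)$. Letting $M$ tend to infinity in
  Lemma~\ref{lem:free}, we see that it suffices to prove $m \le 4 n \log_2 k$ for
  every $H$-free family $(b_1, \ldots, b_m)$ in an abelian group $G$ of order
  $p^n$. Because $\pm 1 \in H$, the $2^m$ subset sums of this family are
  distinct. Hence $m \le n \log_2 p$, which settles the case $p \le k^4$.

  Let $p > k^4$. Then $1 + p\Z_p \subseteq H$. For a complex character $\chi$ of
  $G$, let $\alpha_i (\chi)$ be the mean of $\chi (h b_i)$ over the image of $H$
  in $\Z / p^n \Z$. This number is real because $-1 \in H$. It is $1$ if
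  $\chi (b_i) = 1$, and it is $0$ if the order of $\chi (b_i)$ exceeds $p$. If
  this order is $p$, then the estimate for Gauss sums gives
  $|\alpha_i (\chi)| \le 1/\beta$, where $\beta := (p-1)/(k \sqrt{p})$. Thus
  $1 + \beta \alpha_i (\chi) \ge 0$ in all cases. Expanding the product and using
  that the family is $H$-free, we obtain
  \[
    \sum_\chi \prod_{i=1}^m (1 + \beta \alpha_i (\chi)) = p^n.
  \]
  The summand of the trivial character shows $(1 + \beta)^m \le p^n$. Since
  $1 + \beta \ge \sqrt{p}/k > p^{1/4}$, it follows that $m \le 4n$.
\end{proof}

\section{Sharpness and the remaining cases} \label{sec:sharp}

The bound $rk^2$ is attained in the following classical example
(cf.\ \cite{DL1}). Let $K$ have a residue field of order $p$, and let
$k := p-1$. If $x_1, \ldots, x_k \in K$ are not all $0$, then
$x_1^k + \cdots + x_k^k$ is a unit times a power of $\pi^k$. Therefore the form
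\[
  \sum_{i=0}^{k-1} \pi^i \, (x_{i1}^k + \cdots + x_{ik}^k)
\]
in $k^2$ variables has only the trivial zero. Taking $r$ copies in disjoint sets
of variables, we obtain a system in $rk^2$ variables without a nontrivial
solution. In particular, for every odd prime $p$ and every $r$, exactly
$r(p-1)^2 + 1$ variables are needed to guarantee a nontrivial zero of $r$
diagonal forms of degree $p-1$ over $\Q_p$.

Our use of pure powers in Lemma~\ref{lem:descent} is essential. If $\zeta \in \mu$
has order $p^{2M}$, then
\[
  \Psi (x) := \prod_{b = 1}^{p^M - 1} \big( \zeta^{(x-b)^2} - 1 \big)
\]
is a $\Lambda$-linear combination of characters of quadratic polynomials, and it
vanishes on $\Z_p \setminus p^M \Z_p$. However, by~\eqref{eq:zeta},
$v (\Psi (0)) = \sum_{i=1}^M p^{-i}$ stays bounded as $M$ grows.

For $p = 2$ and even $k$, Hensel lifting requires the additional factor $\pi$ in
$J(k)$. This factor is the source of the exceptions in Theorems~\ref{thm:artin}
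and~\ref{thm:Qp}, and it leaves the following question.

\begin{prb}
  Does $s > rk^2$ suffice over $\Q_2$ for $k \in \{2,4,8\}$? Does it suffice over
  every finite extension of $\Q_2$ for $k = 2^\nu$ and $k = 3 \cdot 2^\nu$ with
  $\nu \ge 1$?
\end{prb}

\end{document}
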